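\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{thmintro}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remarkintro}{Remark}

\newcommand{\C}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}
\newcommand{\cT}{\mathcal T}
\newcommand{\fS}{\mathfrak S}
\newcommand{\Half}{\mathrm{Half}}
\newcommand{\Stab}{\mathrm{Stab}}
\newcommand{\Prob}{\mathrm{Prob}}
\newcommand{\ov}{\overline}

\title[Measure equivalence rigidity of Dehn twist quotients]{Measure equivalence rigidity of mapping class groups mod powers of twists}
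\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $S$ be a finite-type surface of genus at least three, or a sphere with at least seven punctures. We prove that the quotient of the mapping class group of $S$ by suitable large powers of all Dehn twists is superrigid for measure equivalence: every countable group measure equivalent to it is virtually isomorphic to it. It follows that all its free ergodic probability measure preserving actions are superrigid for orbit equivalence. In genus at least three, the measure equivalence class determines both the surface and the exponent.

Kida's proof for mapping class groups detects infinite groups of twists, and these become finite in the quotient. We detect decompositions of the surface into two halves instead, using a structure theorem for measurable cocycles into hierarchically hyperbolic groups.

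\textbf{Keywords}: Mapping class group, Dehn twist quotients, measure equivalence, orbit equivalence, hierarchical hyperbolicity.

MSC class: 20F65 (primary), 37A20, 57K20 (secondary)
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsubsection*{Dehn twist quotients}
Let $S$ be a connected orientable surface of finite type, with mapping class group $MCG(S)$ and extended mapping class group $MCG^\pm(S)$. Let $DT_K$ be the normal subgroup generated by the $K$-th powers of all Dehn twists, and put
\[G=MCG(S)/DT_K,\qquad G^\pm=MCG^\pm(S)/DT_K.\]
These groups play the role of Dehn fillings of the mapping class group. For suitable $K$, Dahmani described the kernel $DT_K$ \cite{Da}, and $G$ is acylindrically hyperbolic \cite{dfdt} and hierarchically hyperbolic \cite{BHMS}. The groups also arise from quantum representations \cite{Fun}, and as outer automorphism groups of power quotients of surface groups \cite{CSW}.

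How much of the rigidity of $MCG(S)$ survives the filling? For spheres with at least seven punctures, Mangioni and Sisto \cite{MS} proved that $G$ is quasi-isometrically rigid and computed its abstract commensurator. They later found the automorphisms of $G^\pm$ for five punctures \cite{MS2}. Here we treat rigidity in measured group theory, both for their spheres and in every genus $g\ge3$.

\subsubsection*{Rigidity results}
A \emph{coupling} of two countable groups is a non-zero standard $\sigma$-finite measure space on which they have commuting, free, measure preserving actions, each with a fundamental domain of finite measure. The groups are \emph{measure equivalent} if a coupling exists. Kida proved that a group measure equivalent to a non-exceptional mapping class group is virtually isomorphic to it \cite{Kida}. This property, \emph{superrigidity}, fails even for higher rank lattices, which are measure equivalent to all other lattices in the same Lie group \cite{Fu1}. It has since been established for certain normal subgroups of mapping class groups \cite{CK}, for certain Artin groups \cite{HH}, and for $\mathrm{Out}(F_N)$ \cite{GH}, among others. It does not pass to quotients in general.

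Call $S$ \emph{admissible} if it has genus at least $3$ and any number of punctures, or if it is a sphere with at least $7$ punctures. As in \cite{MS}, a statement holds \emph{for all large multiples} $K$ if it holds for all positive multiples of some $K_0=K_0(S)$.

\begin{thmintro}[Measure equivalence rigidity]\label{thm:ME}
Let $S$ be admissible. For all large multiples $K$, every countable group $\Lambda$ which is measure equivalent to $G$ admits a homomorphism $\Lambda\to G^\pm$ with finite kernel and finite index image.
\end{thmintro}

The proof describes all couplings, and therefore all orbit equivalences.

\begin{thmintro}[Orbit equivalence rigidity]\label{thm:OE}
Let $S$ be admissible. For all large multiples $K$ the following holds. Let $G^\pm\curvearrowright X$ and $\Lambda\curvearrowright Z$ be free ergodic probability measure preserving actions, with $\Lambda$ countable. If they are stably orbit equivalent, then there is $\tau\colon\Lambda\to G^\pm$ with finite kernel and finite index image such that $G^\pm\curvearrowright X$ is induced from $\tau(\Lambda)\curvearrowright Z/\ker\tau$.
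\end{thmintro}

Although finite subgroups are invisible to measure equivalence, the order of the twists can be recovered.

\begin{thmintro}[Classification]\label{thm:class}
Let $S,S'$ have genus at least $3$, and let $K,K'$ be large multiples for $S,S'$ respectively. Then $MCG(S)/DT_K$ and $MCG(S')/DT_{K'}$ are measure equivalent if and only if $S\cong S'$ and $K=K'$.
\end{thmintro}

As a special case of the description of couplings, $G^\pm$ is its own abstract commensurator (Corollary \ref{cor:comm}). In genus at least $3$ this is the algebraic part of \cite[Question 2]{MS}.

\begin{remarkintro}
We do not treat surfaces of genus $1$ or $2$, or spheres with fewer than seven punctures. We also make no claim about quasi-isometries: neither of the two kinds of rigidity implies the other.
\end{remarkintro}

\subsection{Open questions}
Admissibility is only needed for the combinatorial Theorem \ref{thm:comb}.

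\begin{question}
Does Theorem \ref{thm:ME} hold in genus $1$ and $2$ when there are enough punctures?
\end{question}

In complexity two the group $G$ is hyperbolic \cite{dfdt}, so there are no product subgroups for our method to detect.

\begin{question}
Is $MCG(S_{0,5})/DT_K$ superrigid for measure equivalence?
\end{question}

\subsection{Outline of proofs}
The general scheme is due to Furman \cite{Fu1} and Kida \cite{Kida}. A coupling of $G$ with itself gives a measured groupoid with two cocycles to $G$. One shows that both cocycles single out the same geometric subgroupoids, obtains an automorphism of a combinatorial object, and proves that this automorphism comes from $G^\pm$.

Kida recognises curve stabilisers through their infinite normal subgroups of twists, and controls amenable subgroupoids through the Thurston boundary. Neither tool is available in $G$. We use \emph{halves}, that is, connected subsurfaces with connected complement, both of positive complexity. The stabiliser of a half is virtually a product of two non-amenable groups. Theorem \ref{thm:extract} shows that a coupling preserves these products and their factors. Rigidity for products of negatively curved groups goes back to Monod and Shalom \cite{MoSh}.

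The Thurston boundary is replaced by Theorem \ref{thm:HHG}, which holds for every hierarchically hyperbolic group. It adapts an argument of Adams \cite{Adams}, in the form developed in \cite{KidaMem,HH,GH}. Amenability of the boundary action is obtained by averaging over hulls, in the spirit of \cite{Oz,SW}.

\subsubsection{Combinatorial rigidity}
It remains to understand the automorphisms of the poset of halves modulo $DT_K$. For spheres this is done in \cite{MS}. In higher genus we recover non-separating curves from pairs of tori, following the sharing pairs of Brendle and Margalit \cite{BM}; see also \cite{Bow,HT}. We then lift a finite rigid set, as Mangioni and Sisto do. All lifts come from one general statement, Lemma \ref{lem:glue}, which extends the cut set arguments of \cite{dfdt,BHMS,MS}.

\subsection{Outline of sections}
Section \ref{sec:setting} fixes notation, Section \ref{sec:lift} contains the lifting results, and Section \ref{sec:comb} proves combinatorial rigidity. Section \ref{sec:HHG} concerns cocycles into hierarchically hyperbolic groups and is independent of the earlier sections. It is applied in Section \ref{sec:extract}. Theorems \ref{thm:ME} and \ref{thm:class} are proved in Section \ref{sec:ME}, and Theorem \ref{thm:OE} in Section \ref{sec:OE}.

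\section{Setting and main tools}\label{sec:setting}

\subsection{Curves and domains}
Curves are simple, closed and essential, and are considered up to isotopy. Multicurves may be empty. We write $d_s(x,y)$ for the diameter of the union of the projections of $x$ and $y$ to the annulus around $s$. It is defined when both curves cross $s$.

A \emph{domain} is a component $U$ of the complement of a multicurve which is not a pair of pants. Its boundary $\partial U$ is the set of curves bordering it. Domains are \emph{orthogonal} if they are disjoint, and \emph{nested} if one contains the other. We regard $U$ as a punctured surface, with curve graph $\C(U)$, which is the Farey graph in complexity one. A curve \emph{lies in} $U$ if it is a vertex of $\C(U)$. It \emph{avoids} $U$ if it does not lie in $U$ and does not cross $\partial U$. Put
\[\Gamma_U=MCG(U)/DT_K(U),\qquad X_U=\C(U)/DT_K(U).\]

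\begin{definition}
A domain $U$ is a \emph{half} if $S-\partial U$ consists of $U$ and one other domain $U^c$, and each curve of $\partial U$ borders both.
\end{definition}

The \emph{class} of a curve, multicurve or domain is its $DT_K$-orbit, denoted with a bar. A relation holds between classes if it holds between some representatives.

\subsection{Complexity reduction and hierarchical hyperbolicity}
We use two known results. We apply them to $S$ and to its domains, of which there are finitely many topological types. The first is \cite[Corollary 3.6, Proposition 5.1]{dfdt}, as formulated in \cite[Proposition 2.3]{MS}.

\begin{prop}\label{prop:reduce}
Let $S$ have complexity at least $2$, and fix $\Theta>0$. For all large multiples $K$ there is a map from $DT_K$ to a well-ordered set, called complexity, with the following property. For every curve $x$ and every $g\in DT_K-\{1\}$ there are a curve $s$ and $\gamma\in\langle T_s^K\rangle$ such that $\gamma g$ has smaller complexity than $g$, and either $i(x,s)=0$ or $d_s(x,gx)>\Theta$.
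\end{prop}

The second is \cite[Theorem 7.1, Proposition 8.13]{BHMS}, summarised in \cite[Remark 9.2]{MS}, together with \cite[Theorems 2.1 and 5.2]{dfdt}.

\begin{theorem}\label{thm:BHMS}
Let $S$ have complexity at least $2$. For all large multiples $K$, the group $G$ is hierarchically hyperbolic. Its index set is equivariantly identified with the set of classes of non-empty disjoint unions of domains, with nesting and orthogonality as above. The coordinate space of the class of a domain $U$ is equivariantly quasi-isometric to $X_U$. The action of $G$ on $X_S$ is cobounded and non-elementary.
\end{theorem}

If $U$ has complexity one, then $\Gamma_U$ is virtually a cocompact Fuchsian group acting geometrically on $X_U$. It is thus hierarchically hyperbolic with a single index. If $U$ is a one-holed torus, $X_U$ is the $K$-valent triangulation of the hyperbolic plane.

\section{Lifting configurations}\label{sec:lift}

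A \emph{$B$-block} is a finite set of curves such that $d_s(x,y)\le B$ for all $x,y$ in the set and all $s$ crossing both. If a family of finite sets of curves has finitely many $MCG(S)$-orbits, then its members are $B$-blocks for a common $B$.

\begin{lemma}[Gluing]\label{lem:glue}
Fix $n$ and $B$. For all large multiples $K$, given $B$-blocks $Y_1,\dots,Y_n$, there are $k_i\in DT_K$ such that distinct curves of $\bigcup k_iY_i$ have distinct classes.
\end{lemma}

\begin{proof}
Take $\Theta>nB$ in Proposition \ref{prop:reduce}. Suppose $x\in Y_i$ and $x'=gx\in Y_j$ with $g\in DT_K$. We translate the blocks by elements of $DT_K$ so that these two entries become equal, while all entries that were equal stay equal. Finitely many such steps prove the lemma.

We induct on the complexity of $g$. If $x\ne x'$, let $s,\gamma$ be given by Proposition \ref{prop:reduce}. If $i(x,s)=0$, apply $\gamma$ to every block. Otherwise $d_s(x,x')>nB$. Join two blocks when they share a curve crossing $s$, and let $J$ be the connected component of $Y_j$. The triangle inequality shows that $Y_i\notin J$. Apply $\gamma$ to the blocks in $J$ only. A curve shared by a block in $J$ and a block outside $J$ is disjoint from $s$, hence fixed by $\gamma$, so no equality is lost.

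In both cases the two entries have become $x$ and $\gamma gx$, and $\gamma g$ has smaller complexity.
\end{proof}

Taking $n=1$, distinct curves in a $B$-block have distinct classes.

\begin{lemma}\label{lem:restrict}
For all large multiples $K$, if $k\in DT_K$ preserves a multicurve $\sigma$, then it preserves each component $U$ of $S-\sigma$ and restricts to an element of $DT_K(U)$.
\end{lemma}

\begin{proof}
The curves of $\sigma$ have distinct classes, so $k$ fixes each of them. Let $x\in\sigma$. As $kx=x$, only the first alternative of Proposition \ref{prop:reduce} can occur, and $\gamma k$ again fixes $x$. By induction on complexity, $k$ is a product of $K$-th powers of twists about curves disjoint from $x$. This proves the claim for $\{x\}$. Cut along $x$ and repeat in each component. In a component of complexity one, the remaining pieces are pairs of pants and the claim is clear.
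\end{proof}

A \emph{configuration} is a finite tuple of curves and domains. It is \emph{$B$-bounded} if its curves and the boundary curves of its domains form a $B$-block.

\begin{corollary}\label{cor:transfer}
Fix $n$ and $B$. For all large multiples $K$:
\begin{enumerate}
\item Any $n$ configurations which are $B$-bounded can be translated by elements of $DT_K$ so that entries with the same class coincide.
\item A $B$-bounded configuration is determined, among such configurations and up to $DT_K$, by the classes of its entries.
\item Two entries of a $B$-bounded configuration are equal, nested or orthogonal if and only if their classes are.
\end{enumerate}
\end{corollary}

\begin{proof}
After applying Lemma \ref{lem:glue}, two domains with the same class have the same boundary, so they coincide by Lemma \ref{lem:restrict}. This gives (1), and (2) is a special case. For (3), apply (1) to the given configuration and to a pair of representatives satisfying the relation.
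\end{proof}

We refer to (1) as \emph{lifting simultaneously}. It will be used for finitely many values of $n$ and $B$, depending only on $S$. From now on $K$ is a large multiple for all of them.

For a domain $U$, let $G_U\le G$ be generated by the twists about curves lying in $U$. This subgroup depends only on $\ov U$.

\begin{lemma}\label{lem:qU}
Let $U$ be a domain.
\begin{enumerate}
\item Restriction defines a homomorphism $q_U\colon\Stab_G(\ov U)\to\Gamma_U$, and identifies the classes of curves lying in $\ov U$ with the vertices of $X_U$.
\item The group $q_U(G_U)$ has finite index in $\Gamma_U$. In particular $G_U$ is non-amenable, has elements of infinite order, and has no finite orbit in $X_U$.
\item If $S-\sigma$ consists of $U$ and pairs of pants, then $q_U$ has finite kernel on $\Stab_G(\ov\sigma)$, and $G_U$ has finite index in $\Stab_G(\ov\sigma)$. The class of a pants decomposition has finite stabiliser.
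\end{enumerate}
\end{lemma}

\begin{proof}
Item (1) follows from Lemma \ref{lem:restrict} and Corollary \ref{cor:transfer}(2). Item (2) holds because twists generate the pure mapping class group of $U$. For (3), an element of the kernel has a representative preserving $\sigma$ and restricting to the identity on $U$. Such mapping classes are virtually multitwists about $\sigma$, which have finite image in $G$. The same applies to a pants decomposition.
\end{proof}

\section{Combinatorial rigidity}\label{sec:comb}

Let $\Half(S,K)$ be the set of classes of halves, with the nesting relation and the involution $\ov U\mapsto\ov{U^c}$. An \emph{isomorphism} is a bijection preserving both. It also preserves orthogonality, as $U$ is orthogonal to $V$ exactly when it is nested in $V^c$.

By a \emph{torus} we mean a half of genus one with one boundary curve and no punctures. In genus at least $3$, let $\cT$ be the set of classes of tori. For a sphere, let $\cT$ be the set of unordered pairs of complementary classes of halves.

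\begin{theorem}\label{thm:comb}
Let $S$ be admissible. For all large multiples $K$, every automorphism of $\Half(S,K)$ preserves $\cT$, and agrees on $\cT$ with a unique element of $G^\pm$.
\end{theorem}

We begin with a remark used for uniqueness. Consider the non-separating curves if the genus is at least $3$, and the boundaries of halves if $S$ is a sphere. In both cases finitely many of these curves fill $S$, and $MCG^\pm(S)$ has no non-trivial finite normal subgroup (see \cite[Section 10]{MS}). So some finite set $Y_0$ of such curves has trivial pointwise stabiliser in $MCG^\pm(S)$. By Corollary \ref{cor:transfer}(2),
\begin{equation}\label{eq:Y0}
\text{only the identity of $G^\pm$ fixes the class of every curve of $Y_0$.}
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:comb} for spheres]
The set $\cT$ is the vertex set of the graph $\C^{ss}/DT_K$ of \cite{MS}. Two distinct vertices are adjacent exactly when a side of one is nested in a side of the other. So we obtain an automorphism of this graph. By \cite[Theorems 7.1 and 3]{MS}, every such automorphism is induced by an element of $G^\pm$. This element is unique by \eqref{eq:Y0}.
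\end{proof}

For the rest of the section $S$ and $S'$ have genus at least $3$, and $\theta\colon\Half(S,K)\to\Half(S',K')$ is an isomorphism.

\subsection{Linked tori}
A \emph{two-holed torus} is a half of genus one with two boundary curves and no punctures.

\begin{lemma}\label{lem:tori}
The map $\theta$ sends tori to tori, and two-holed tori to halves with $\chi=-2$. Moreover $S\cong S'$.
\end{lemma}

\begin{proof}
If $U\subsetneq V$ are halves then $|\chi(U)|<|\chi(V)|$, since $U^c$ is connected and is not an annulus. So a chain of halves has at most $|\chi(S)|-1$ terms, and in a chain of that length the $i$-th term has $|\chi|=i$. Halves with $|\chi|=1$ are tori. Every torus lies in a two-holed torus, and this pair extends to a chain of maximal length: add the punctures one at a time, and then add pairs of pants, keeping the complement connected, until the complement is a torus. Chains of classes lift to chains. This proves the first claim, and shows that $\chi(S)=\chi(S')$. Finally, the genus is the maximal number of pairwise orthogonal classes of tori, as one sees by lifting simultaneously.
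\end{proof}

Let $T$ be a torus in a two-holed torus $V$. There is a unique arc $a$ disjoint from $T$ joining the two boundary curves of $V$, and $T$ is obtained by cutting $V$ along $a$.

\begin{definition}
Distinct tori $T,T'$ are \emph{linked} if they lie in a two-holed torus $V$ and the corresponding arcs $a,a'$ are disjoint.
\end{definition}

In this case $V=V(T,T')$ is the subsurface filled by $T$ and $T'$. The complement of $a\cup a'$ in $V$ is an annulus. Its core $y(T,T')$ is the only curve lying in both tori, since two distinct curves in a torus fill it. Linked pairs form finitely many orbits, so $V$ and $y$ are well defined on linked pairs of classes.

\begin{lemma}\label{lem:linked}
Distinct tori $T,T'$ are linked if and only if there are a half $V$ with $\chi(V)=-2$ containing both, and orthogonal halves $W,W'$, such that $W$ is orthogonal to $T$, $W'$ is orthogonal to $T'$, and neither is orthogonal to $V$. Consequently $\theta$ preserves linked pairs, and $\theta V(T,T')=V(\theta T,\theta T')$ on classes.
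\end{lemma}

\begin{proof}
Suppose $T,T'$ are linked, and let $\partial V=\{\delta_1,\delta_2\}$. As $V^c$ has positive genus, it contains a pair of pants bounded by $\delta_1$ and two curves $d,d'$, with connected complement in $V^c$. Extend $a$ and $a'$ through $V^c$ to disjoint curves $e,e'$, where $e$ crosses $d$ once and misses $d'$, and $e'$ crosses $d'$ once and misses $d$. Take for $W$ and $W'$ the tori filled by $e\cup d$ and $e'\cup d'$.

Conversely, the complement of $T$ in $V$ is a pair of pants $P$. Call its other two ends $\delta_1,\delta_2$; one of them could be a puncture. Use geodesic representatives. As $W$ meets $V$ but not $T$, it contains an essential arc $b$ of $V$ inside $P$, and $T$ is the only torus in $V$ missing $b$. Likewise $W'$ gives an arc $b'$, disjoint from $b$. Each arc either joins $\delta_1$ to $\delta_2$, or is based at one end and cuts off a neighbourhood of the other. If one arc is of the second kind, the other lies in the region it cuts off or is parallel to it, which forces $T=T'$. So both arcs join $\delta_1$ to $\delta_2$, and $T,T'$ are linked.

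For the last claim, choose $V,W,W'$ for one linked pair in each orbit. By Corollary \ref{cor:transfer}(3) the classes satisfy all the listed conditions, and so do their images under $\theta$. Lift the nestings and orthogonalities among the images simultaneously. The negative conditions hold for any representatives. So the lifts are linked, and they fill the lift of $\theta\ov V$.
\end{proof}

\subsection{Non-separating curves}

\begin{lemma}\label{lem:curves}
There is a bijection, still denoted $\theta$, between the classes of non-separating curves of $S$ and $S'$ such that $\theta y(T,T')=y(\theta T,\theta T')$ on classes. It preserves the relation of lying in a torus.
\end{lemma}

\begin{proof}
Suppose $T,T',T''$ are pairwise linked and $T''\not\subset V(T,T')$. Then $y(T,T'')=y(T',T'')$, as otherwise these curves would fill $T''$ inside $V(T,T')$. This curve lies in $T$ and $T'$, so all three pairs give the same curve.

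Now fix a non-separating curve $\alpha$, and cut $S$ along it to get $F$. The tori in which $\alpha$ lies correspond to arcs of $F$ joining the two copies of $\alpha$. Linked pairs with $y=\alpha$ correspond to pairs of disjoint arcs with connected complement. Three disjoint arcs with connected complement give a triple as above. Indeed, the three tori span a subspace of rank $4$ in mod $2$ homology, while $H_1(V(T,T'))$ has rank $3$. These triples form finitely many orbits. By Lemma \ref{lem:linked} and Corollary \ref{cor:transfer}, their images under $\theta$ lift to triples as above. So the three image pairs give the same class of curves.

We use the following consequence of the connectivity of the ordered arc complex \cite[Section 4]{Wahl}. In a surface of genus at least $2$ with two marked boundary points, any two non-separating arcs joining these points are connected by a sequence of such arcs, in which consecutive arcs have disjoint interiors and connected complement.

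Apply this first to $F$ cut along the arc of $T$, which has genus at least $2$. It shows that $y(\theta T,\theta T')$ is the same for all $T'$ linked to $T$ with $y(T,T')=\alpha$. Apply it next to $F$ itself, and use that $y$ is symmetric. It shows that this class does not depend on $T$ either. We define $\theta\ov\alpha$ to be this class. The same construction for $\theta^{-1}$ gives the inverse. The last claim holds because every curve lying in $T$ has the form $y(T,T')$.
\end{proof}

\begin{lemma}\label{lem:adjacent}
If $\alpha,c$ lie in a torus $T$ and meet once, then $\theta\ov\alpha,\theta\ov c$ have representatives which lie in a representative of $\theta\ov T$ and meet once. Moreover, $\theta$ preserves disjointness of non-separating curves.
\end{lemma}

\begin{proof}
Choose a two-holed torus $V\supset T$, with arc $a$. There are disjoint arcs $a',a''$ in $V-a$ which join the two boundary curves of $V$ and miss $\alpha$ and $c$ respectively. They give pairwise linked tori $T,T',T''$ in $V$ with $y(T,T')=\alpha$ and $y(T,T'')=c$. The images lift simultaneously to pairwise linked tori in one two-holed torus, so their three arcs are disjoint. Two disjoint essential arcs in a one-holed torus miss curves which are equal or meet once. They are not equal here, as $\theta$ is injective. This proves the first claim.

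Suppose $i(\alpha,c)=1$, and put $\alpha^\pm=T_c^{\pm1}\alpha$. These are the only two curves in the torus filled by $\alpha\cup c$ that meet both $\alpha$ and $c$ once. For every curve $\beta$,
\begin{equation}\label{eq:trace}
\max\{i(\alpha^+,\beta),i(\alpha^-,\beta)\}=i(\alpha,\beta)+i(c,\beta).
\end{equation}
This known formula (compare \cite{Luo}) follows by pinching $\beta$ in the trace identity
\[\cosh\tfrac{\ell(\alpha^+)}2+\cosh\tfrac{\ell(\alpha^-)}2=2\cosh\tfrac{\ell(\alpha)}2\cosh\tfrac{\ell(c)}2.\]
Let $\alpha,\beta$ be distinct disjoint non-separating curves. For one such pair in each orbit, choose $c$ meeting both once. Then $\beta$ meets each of $c,\alpha^+,\alpha^-$ once. Apply $\theta$, and lift simultaneously the torus, the four curves in it, the curve $\beta$, and all these intersections equal to one. The lifts of $\theta\ov{\alpha^\pm}$ are distinct, so they are the two twists of the lift of $\theta\ov\alpha$. By \eqref{eq:trace}, the lifts of $\theta\ov\alpha$ and $\theta\ov\beta$ are disjoint.
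\end{proof}

\begin{corollary}\label{cor:K}
We have $K=K'$.
\end{corollary}

\begin{proof}
By Lemmas \ref{lem:curves} and \ref{lem:adjacent}, applied to $\theta$ and $\theta^{-1}$, the graphs $X_T$ and $X_{\theta T}$ are isomorphic. Their valences are $K$ and $K'$.
\end{proof}

\subsection{The finite rigid set}
A finite subcomplex of the complex of non-separating curves is \emph{rigid} if every locally injective simplicial map from it to that complex is induced by an element of $MCG^\pm(S)$. In genus at least $3$, de Pool proved that the complex is an increasing union of finite rigid subcomplexes \cite[Theorem 1.2]{dP}.

\begin{proof}[Proof of Theorem \ref{thm:comb} in genus at least $3$]
Let $\theta$ be an automorphism. Choose a finite rigid $Y$ containing $Y_0$ and $tY_0$, for all $t$ in a finite symmetric generating set of $MCG^\pm(S)$.

Let $f\in MCG^\pm(S)$. The map $x\mapsto\theta(\ov{fx})$ is injective on the vertices of $Y$, and sends edges to disjoint pairs of classes. Lifting all vertices and edges simultaneously gives an injective simplicial map from $Y$ to the complex of non-separating curves. By rigidity, $\theta$ agrees on the classes of $fY$ with some $g_f\in G^\pm$. The elements $g_f$ and $g_{ft}$ agree on the classes of $ftY_0$, so they are equal by \eqref{eq:Y0}. Hence $g_f=g$ does not depend on $f$, and $\theta=g$ on all classes of non-separating curves.

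By Corollary \ref{cor:transfer}, the class of a torus is determined by two distinct classes of curves lying in it. So $\theta=g$ on $\cT$. An element acting trivially on $\cT$ fixes every class $y(T,T')$, so it is trivial by \eqref{eq:Y0}.
\end{proof}

\section{Cocycles into hierarchically hyperbolic groups}\label{sec:HHG}

\subsection{Measured groupoids}
A \emph{groupoid} is a discrete measure preserving Borel groupoid over a standard finite measure space $Y$, with source and range maps $s,r$. See \cite[Section 3]{GH} for background. All sets and maps are Borel, null sets are ignored, and restrictions are to subsets of positive measure. A \emph{cocycle} is a homomorphism $c\colon\cH\to\Gamma$ to a countable group. A subgroupoid $\cN$ \emph{normalises} a subgroupoid $\cH$ if $\cN$ is covered by countably many bisections $b$ which conjugate $\cH|_{s(b)}$ onto $\cH|_{r(b)}$.

Let $Z$ be a countable $\Gamma$-set. Then $\cH$ acts on $Y\times Z$ through $c$, preserving the product with counting measure. We call $z$ \emph{periodic at $y$} if $(y,z)$ lies in the essential union of the invariant sets with finite fibres over $Y$. Equivalently, one may use invariant sets of finite measure. The following properties are immediate.
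\begin{itemize}
\item Periodicity is unchanged by restriction, and passes to subgroupoids.
\item The set of periodic pairs is invariant under every subgroupoid normalising $\cH$.
\item An equivariant map from $Z$ to finite subsets of $Z'$ takes periodic elements to sets of periodic elements.
\item An invariant integrable function on $Y\times Z$ is supported on periodic pairs.
\end{itemize}

We call $c$ \emph{amenable} if there are maps $m_n\colon Y\to\Prob(\Gamma)$ such that $\|c(h)m_n(s(h))-m_n(r(h))\|_1\to0$ in measure along every bisection. This passes to subgroupoids and restrictions. It is unaffected by enlarging $\Gamma$, or by dividing it by a finite normal subgroup. Taking a weak$^*$ limit shows that an amenable cocycle admits an equivariant map $Y\to\Prob(\Omega)$, for every compact metrisable $\Gamma$-space $\Omega$.

A cocycle $\rho\colon\cG\to\Gamma$ is of \emph{orbit type} if $\cG$ is a restriction of the groupoid of a finite measure preserving $\Gamma$-action, and $\rho$ is its natural cocycle. Such a cocycle has trivial kernel. If $N\le \Gamma$ normalises $H\le\Gamma$, then $\rho^{-1}(N)$ normalises $\rho^{-1}(H)$.

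\begin{lemma}\label{lem:basic}
Let $c,c'$ be cocycles on $\cH$.
\begin{enumerate}
\item Suppose $z$ is $c$-periodic at all points of $Y_0$, and put $\cH_0=\cH|_{Y_0}\cap c^{-1}(\Stab\,z)$. Then $\cH$ and $\cH_0$ have the same $c'$-periodic elements over $Y_0$, in any set. If $c'$ is amenable on $\cH_0$, it is amenable on a restriction of $\cH$.
\item If $c$ is amenable and has trivial kernel, then $c'$ is amenable.
\item Let $\rho$ be of orbit type, let $\cH=\rho^{-1}(H)$, and let $c=q\circ\rho$ for a homomorphism $q$ defined on $H$. Then $z$ is periodic if and only if $q(H)z$ is finite. If $q(H)$ is amenable then so is $c$, and if $c$ is amenable on a restriction then so is $q(H)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) After a countable partition of $Y_0$, the saturation $E$ of $Y_0\times\{z\}$ has finite fibres. The groupoid $\cH_0$ is the restriction of $\cH\ltimes E$ to $Y_0\times\{z\}$. Transport an equivariant family of finite sets, or an almost equivariant family of measures, to all of $E$. Then take the union, or the average, over the fibres of $E\to Y$.

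(2) The action of $\cH$ on $Y\times\Gamma$ is free, and an orbit meets each $Y\times\{\gamma\}$ at most once. So it has a Borel transversal, and there is a map $F$ from $Y\times\Gamma$ to the target of $c'$ with $F(h\cdot p)=c'(h)F(p)$. Push $m_n(y)$ forward by $F(y,\cdot)$.

(3) Finite orbits and F{\o}lner sets give one direction. For the other, transport the finite sets or the measures to the $H$-saturation, and integrate against the finite invariant measure.
\end{proof}

\subsection{HHS background}
Let $(\Gamma,\fS)$ be a hierarchically hyperbolic group, with word metric $d$, equivariant projections $\pi_U$, and distances $d_U$ in the coordinate spaces. In this section $S$ denotes the maximal index and $\cX$ its coordinate space, onto which $\pi_S$ is coarsely surjective. We write $(x|y)_z$ for the Gromov product of the images in $\cX$.

Let $H_C(x,y)$ be the set of $z\in\Gamma$ such that, for every $U$, the projection $\pi_U(z)$ is $C$-close to a geodesic from $\pi_U(x)$ to $\pi_U(y)$. Besides the axioms, we use the following facts, for a fixed large $C_0$.
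\begin{enumerate}
\item[(H1)] Any $x,y$ are joined by a hierarchy path, which lies in $H_{C_0}(x,y)$. A set of pairwise non-transverse indices has bounded size \cite{BHS2}.
\item[(H2)] The coarse median $m(x,y,z)$ lies in the sets $H_{C_0}$ of all three pairs. If $z\in H_C(x,y)$, then $d(z,m(x,y,z))$ is bounded in terms of $C$ \cite{BHS2}.
\item[(H3)] The set $H_C(x,y)$ is finite, and its intersections with balls of radius $n$ have size bounded by a polynomial in $n$ that depends only on $C$. Indeed, it is uniformly quasi-isometric to an interval in a CAT(0) cube complex of bounded dimension \cite[Theorem 2.1]{BHSq}, and such intervals embed isometrically in some $\mathbb Z^\nu$ \cite{BCGNW}.
\item[(H4)] A hierarchy ray has unbounded projection to some coordinate space \cite[Lemma 3.3]{DuHS}.
\end{enumerate}

\begin{lemma}\label{lem:stable}
For every $C$ there are $L,C'$ such that, if $z\in H_C(x,y)$ and $(x|x')_z\ge L$, then $z\in H_{C'}(x',y)$.
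\end{lemma}

\begin{proof}
As $(x|y)_z$ is bounded and $L$ is large, $(x'|y)_z$ is bounded. This handles $S$. Let $U\neq S$. If $\rho^U_S$ is far from a geodesic $[x,x']$ in $\cX$, then $d_U(x,x')$ is bounded by bounded geodesic image, and we are done. Otherwise $\rho^U_S$ is near a point $p$ with $(x|p)_z$ about $L$ or larger. Then $p$ is far from $[z,y]$, so $d_U(z,y)$ is bounded.
\end{proof}

For $a,b\in\Gamma\cup\partial\cX$, let $I(a,b)$ be the set of $z$ which lie in $H_{C_0}(a_n,b_n)$ for all $n$, for some sequences $a_n\to a$ and $b_n\to b$ in $\Gamma$. Here convergence to a point of $\partial\cX$ is measured in $\cX$, and a sequence converging to a point of $\Gamma$ is constant. These sets are equivariant, and $z\in I(a,b)$ is a closed condition on $(a,b)$. Applying Lemma \ref{lem:stable} at most twice gives a constant $C_1$ with this property:
\begin{enumerate}
\item[$(*)$] For bounded $Q\subset\cX$ there are $a'',b''\in\Gamma$ such that $H_{C_0}(a',b')\cap\pi_S^{-1}(Q)\subset H_{C_1}(a'',b'')$ for all $a',b'$ close enough to $a,b$.
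\end{enumerate}
In particular $I(a,b)\cap\pi_S^{-1}(Q)$ is finite, and $I(a,b)$ has polynomial growth by (H3).

\begin{lemma}\label{lem:boundary}
\leavevmode
\begin{enumerate}
\item There is an equivariant Borel map from triples of distinct points of $\partial\cX$ to non-empty finite subsets of $\Gamma$.
\item There are a constant $A$ and Borel maps $m_{M,\epsilon}\colon\partial\cX\to\Prob(\Gamma)$, for $M\in\mathbb N$ and $\epsilon>0$, such that for all $g$ and $\xi$,
\[\limsup_{\epsilon\to0}\|g\,m_{M,\epsilon}(\xi)-m_{M,\epsilon}(g\xi)\|_1\le A|g|/M.\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take $I(\xi_1,\xi_2)\cap I(\xi_2,\xi_3)\cap I(\xi_1,\xi_3)$. Its image in $\cX$ is bounded, so it is finite. The medians of triples converging to $(\xi_1,\xi_2,\xi_3)$ also have bounded image in $\cX$. By $(*)$ a subsequence of them is constant, so the set is non-empty.

(2) The set $I(x,\xi)$ is infinite. To see this, take points at a prescribed $d_S$-distance from $x$ on hierarchy paths from $x$ to $b_n\to\xi$, and use $(*)$ to pass to a constant subsequence.

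There is also a uniform $R$ such that all but finitely many points of $I(x,\xi)$ are $R$-close to $I(1,\xi)$. Indeed, all but finitely many $z\in I(x,\xi)$ satisfy $(x|1)_z\geq L$. For these, $z\in H_{C_1}(1,b_n)$ by Lemma \ref{lem:stable}. By (H2) the medians $m(1,b_n,z)$ are uniformly close to $z$, and a constant subsequence gives a point of $I(1,\xi)$.

Let $k_\xi(z)=\min\{|x|:z\in I(x,\xi)\}$, which may be infinite, and put
\[f_\xi(z)=e^{-\epsilon|z|}\max\{0,M-k_\xi(z)\},\qquad w_\epsilon(J)=\sum_{z\in J}e^{-\epsilon|z|}.\]
The function $f_\xi$ is summable by polynomial growth. Let $m_{M,\epsilon}(\xi)$ be its normalisation. Since $|k_{g\xi}(gz)-k_\xi(z)|\le|g|$,
\[\|gf_\xi-f_{g\xi}\|_1\le|g|\,w_\epsilon(\{k_{g\xi}\le M+|g|\})+(e^{\epsilon|g|}-1)\|f_\xi\|_1.\]
Put $w=w_\epsilon(I(1,g\xi))$. Then $w\to\infty$ as $\epsilon\to0$, and $\|f_{g\xi}\|_1\ge Mw$. By the previous paragraph,
\[w_\epsilon(\{k_{g\xi}\le M+|g|\})\le e^{\epsilon R}\,|B(1,R)|\,w+O(1).\]
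The claim follows with $A=2|B(1,R)|$.
\end{proof}

\subsection{Irreducible subgroupoids}
Let $c\colon\cG\to\Gamma$ be a cocycle, and put $Z=\Gamma\sqcup(\fS-\{S\})$. A subgroupoid is \emph{irreducible} if no element of $Z$ is periodic for it on a set of positive measure. A \emph{boundary pair} for a subgroupoid is an equivariant map from $Y$ to subsets of $\partial\cX$ with one or two elements.

\begin{theorem}\label{thm:HHG}
Let $\cA\subset\cG$ be irreducible.
\begin{enumerate}
\item The set $c(\cA)$ has unbounded image in $\cX$.
\item If $c$ is amenable on $\cA$, then $\cA$ has a boundary pair.
\item If $\cA$ has a boundary pair, so does every subgroupoid normalising $\cA$.
\item The cocycle $c$ is amenable on every subgroupoid that has a boundary pair.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\Omega$ be the smallest compactification of $\Gamma$ to which the functions $d(x,\cdot)$, $d_U(x,\cdot)$ and $(x'|\cdot)_x$ extend, with $\infty$ allowed as a value. There are countably many of them, so $\Omega$ is a compact metrisable $\Gamma$-space. Put $B(\omega)=\{U:d_U(1,\omega)=\infty\}$. This is equivariant. By the consistency axiom it contains no transverse pair, so it has bounded size.

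Let $\omega\notin\Gamma$ and $z_n\to\omega$. A subsequence of hierarchy paths from $1$ to $z_n$ converges to a hierarchy ray $\gamma$. By (H4) some $\pi_U\circ\gamma$ is unbounded. Hierarchy paths project to unparametrised quasigeodesics, so $U\in B(\omega)$. If $B(\omega)=\{S\}$ then $U=S$, and $(\gamma(t)|\omega)_1\to\infty$. By hyperbolicity, all sequences $x_k$ with $(x_k|\omega)_1\to\infty$ then converge to one point $\xi(\omega)\in\partial\cX$. The map $\xi$ is Borel and equivariant.

Put $\beta(\omega)=\{\omega\}$ for $\omega\in\Gamma$, and $\beta(\omega)=B(\omega)-\{S\}$ otherwise. This is an equivariant finite subset of $Z$ of bounded size, and it is empty exactly when $B(\omega)=\{S\}$. For $\nu\colon Y\to\Prob(\Omega)$, let
\[f_\nu(y,z)=\nu_y\{\omega:z\in\beta(\omega)\}.\]
This function is bounded and integrable. If it is $\cA$-invariant, then it vanishes by irreducibility.

(1) Cover $\cA$ by countably many bisections, closed under inversion, and give them positive symmetric weights with sum one. They define a symmetric Markov operator $P$: choose a bisection, move along it if it is defined at the current point, and stay put otherwise. The operator $P$ acts continuously on the weak$^*$ compact convex set of maps $Y\to\Prob(\Omega)$. Let $\nu$ be a limit point of the averages of $P^n\delta_1$, so that $P\nu=\nu$. Then $f_\nu\in L^2(Y\times Z)$ is fixed by $P$. Its Dirichlet energy is therefore zero, so it is invariant and vanishes. Hence $d_S(1,\omega)=\infty$ for $\nu_y$-almost every $\omega$. But if $d_S(1,\cdot)\le R$ on $c(\cA)$, then every $P^n\delta_1$, and so also $\nu$, is supported on the closed set $\{d_S(1,\cdot)\le R\}$.

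(2) Amenability gives an equivariant $\nu\colon Y\to\Prob(\Omega)$. As $f_\nu=0$, we can push it forward by $\xi$ to an equivariant map $Y\to\Prob(\partial\cX)$. Any such map takes values in measures supported on at most two points. Otherwise its third power would give positive mass to distinct triples, and Lemma \ref{lem:boundary}(1) would produce periodic elements of $\Gamma$.

(3) By taking a countable convex combination, choose an equivariant map $Y\to\Prob(\partial\cX)$ for which the set where the support has two points has maximal measure. Its support $\Lambda(y)$ contains the support of every other equivariant family, since one can average the two. This also holds for families defined on a restriction, as these extend to the saturation. So $\Lambda$ is the largest boundary pair on every restriction of $\cA$. It is therefore preserved by every bisection which conjugates one restriction of $\cA$ onto another.

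(4) Average $m_{M,\epsilon}$ over the boundary pair, and let $M\to\infty$ with $\epsilon=\epsilon(M)$ small enough.
\end{proof}

\section{Extracting combinatorial data from a measure equivalence}\label{sec:extract}

We return to $G=MCG(S)/DT_K$. From now on curves, multicurves and domains stand for their classes, and we omit the bars. By Corollary \ref{cor:transfer}, a multicurve is determined by the set of its curves.

\subsection{Active domains}
Let $c\colon\cH\to G$ be a cocycle. A domain $U$ is \emph{active at $y$} if $U$ is periodic at $y$ and no curve lying in $U$ is periodic at $y$.

If $U$ is active on $Y_0$, then $\cH|_{Y_0}\cap c^{-1}(\Stab\,U)$ is irreducible for the cocycle $q_U\circ c$ to $\Gamma_U$. Indeed, a periodic element of $\Gamma_U$ gives a periodic curve through an orbit map, and a periodic non-maximal index gives one through its boundary. This curve would be periodic for $\cH$ by Lemma \ref{lem:basic}(1).

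\begin{lemma}\label{lem:active}
The following hold at almost every point.
\begin{enumerate}
\item If $U$ is active, then every periodic curve avoids $U$, and every periodic domain contains $U$ or is orthogonal to it.
\item There is a periodic multicurve whose complement consists of the active domains and some pairs of pants.
\item If $\cH'\subset\cH$, each $\cH'$-active domain is nested in an $\cH$-active domain.
\item If $\cH$ normalises $\cH'$, each $\cH'$-active domain is $\cH$-periodic. If also $\cH'\subset\cH$, it is $\cH$-active.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose that, on a set $Y_0$ of positive measure, $U$ is active and $x$ is a periodic curve which does not avoid $U$. Let $V$ be the union of the domains among the components of $S-x$. It neither contains $U$ nor is orthogonal to it. So Theorem \ref{thm:BHMS} provides the bounded set $\rho^V_U$ in the coordinate space of $U$. Hence $\Stab\,U\cap\Stab\,x$ has bounded orbits in $X_U$. By Lemma \ref{lem:basic}(1), the domain $U$ is still active for $\cH|_{Y_0}\cap c^{-1}(\Stab\,U\cap\Stab\,x)$. This contradicts Theorem \ref{thm:HHG}(1).

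The boundary curves of a periodic domain are periodic, so they avoid $U$. Lifting simultaneously gives the second claim.

(2) Take a periodic multicurve $\sigma$ with as many curves as possible. Its complementary domains are periodic, and they are active by maximality. Conversely, let $V$ be active. Every curve of $\sigma$ avoids $V$, so, lifting simultaneously, $V$ is nested in a complementary domain $U$. Since $V$ is periodic and $U$ is active, (1) gives $V=U$.

(3) The multicurve given by (2) for $\cH$ is $\cH'$-periodic. Apply (1).

(4) The $\cH'$-active domains form finite sets which are $\cH$-equivariant, so they are $\cH$-periodic. If $\cH'\subset\cH$, then $\cH$-periodic curves are $\cH'$-periodic.
\end{proof}

Let $\rho$ be of orbit type. By Lemmas \ref{lem:qU} and \ref{lem:basic}(3), the only active domain of $\rho^{-1}(G_U)$ is $U$. If $U$ is a half, the active domains of $\rho^{-1}(\Stab\,U)$ are $U$ and $U^c$. The same statements hold for finite index subgroups.

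\subsection{Halves are preserved}
Let $G'=MCG(S')/DT_{K'}$, where $S,S'$ are admissible and $K,K'$ are large multiples. Let $\cG$ be a groupoid with two cocycles of orbit type, $\rho\colon\cG\to G$ and $\rho'\colon\cG\to G'$. Write $\cG(H)=\rho^{-1}(H)$ and $\cG'(H')=\rho'^{-1}(H')$.

\begin{theorem}\label{thm:extract}
There is a measurable family of isomorphisms $\theta_y\colon\Half(S,K)\to\Half(S',K')$ such that, for almost every $h\in\cG$,
\[\theta_{r(h)}\circ\rho(h)=\rho'(h)\circ\theta_{s(h)}.\]
\end{theorem}

Fix a half $U$ of $S$, and elements $a_1\in G_U$ and $a_2\in G_{U^c}$ of infinite order. Put
\[\cN=\cG(\Stab\,U),\quad\cH_1=\cG(G_U),\quad\cH_2=\cG(G_{U^c}),\quad\cA_i=\cG(\langle a_i\rangle).\]
Then $\cN$ normalises $\cH_1$ and $\cH_2$, while $\cH_2$ normalises $\cA_1$ and $\cH_1$ normalises $\cA_2$. Unless stated otherwise, periodicity and activity now refer to $\rho'$.

Each of these subgroupoids has an active domain at almost every point. Otherwise some pants decomposition would be periodic, and therefore so would $1\in G'$, by Lemma \ref{lem:qU}(3). As $\rho'$ has trivial kernel, Lemma \ref{lem:basic}(1) would make $1\in G$ periodic for $\rho$. This contradicts Lemma \ref{lem:basic}(3), because all five subgroups are infinite.

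\begin{lemma}\label{lem:clash}
Suppose that, on a set $Y_0$ of positive measure, $W$ is active for $\cH_2$ and some active domain of $\cA_1$ is nested in $W$. Then $q_W\circ\rho'$ is amenable on $\cN|_{Y_0}\cap\cG'(\Stab\,W)$. The same holds with the indices exchanged.
\end{lemma}

\begin{proof}
The active domain of $\cA_1$ is $\cH_2$-periodic by Lemma \ref{lem:active}(4), so it equals $W$ by Lemma \ref{lem:active}(1). Restrict all subgroupoids to $Y_0$, intersect them with $\cG'(\Stab\,W)$, and consider the cocycle $q_W\circ\rho'$. The normalisation relations persist, and $\cA_1$ and $\cH_2$ are now irreducible.

The cocycle $\rho$ is amenable on $\cA_1$, so $q_W\circ\rho'$ is too, by Lemma \ref{lem:basic}(2). By Theorem \ref{thm:HHG}(2), $\cA_1$ has a boundary pair. Applying Theorem \ref{thm:HHG}(3) twice, first $\cH_2$ and then $\cN$ have boundary pairs. Conclude by Theorem \ref{thm:HHG}(4).
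\end{proof}

\begin{lemma}\label{lem:half}
At almost every point, $\cN$ has a periodic half.
\end{lemma}

\begin{proof}
Suppose that $\cN$ has exactly one active domain $W$ on a set $Y_0$ of positive measure. After shrinking $Y_0$, it has there a periodic multicurve $\sigma$ whose complement consists of $W$ and pairs of pants. By Lemma \ref{lem:active}(3) and (4), the hypothesis of Lemma \ref{lem:clash} holds. Since $q_W$ has finite kernel on $\Stab\,\sigma$, the cocycle $\rho'$ is amenable on $\cN|_{Y_0}\cap\cG'(\Stab\,\sigma)$. By Lemma \ref{lem:basic}, first $\rho$ is amenable there, then $\rho$ is amenable on a restriction of $\cN$, and finally $\Stab\,U$ is amenable. This is false.

So $\cN$ has two orthogonal active domains $W_1,W_2$. The component of $S'-\partial W_1$ containing $W_2$ is a half. It depends equivariantly on the pair $(W_1,W_2)$, by Corollary \ref{cor:transfer}(2), so it is periodic.
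\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:extract}]
Partition $Y$ into countably many sets $Y_0$, on each of which a fixed half $W$ is periodic for $\cN$. Work on one such set, and put $\cN'=\cG'(\Stab\,W)$.

\emph{Step 1: the stabilisers correspond.} By Lemma \ref{lem:basic}(1), $\cN$ and $\cN\cap\cN'$ have the same periodic elements for both cocycles. By Lemma \ref{lem:half} with the two cocycles exchanged, $\cN'$ has a $\rho$-periodic half $U_1$ at almost every point. Then $U_1$ is $\rho$-periodic for $\cN$. So each curve of $\partial U_1$ avoids $U$ and $U^c$, and hence belongs to $\partial U$. No proper subset of $\partial U$ separates $S$, so $U_1\in\{U,U^c\}$.

Thus $U$ is $\rho$-periodic for $\cN'$. By Lemma \ref{lem:basic}(1) again, $\cN$, $\cN\cap\cN'$ and $\cN'$ all have the same periodic elements. In particular, the active domains of $\cN$ are $W$ and $W^c$.

\emph{Step 2: the factors correspond.} The cocycle $q_W\circ\rho'$ is not amenable on any restriction of $\cN\cap\cN'$. Otherwise Lemma \ref{lem:basic}(1) and (3) would show that $q_W(\Stab\,W)$ is amenable. The same holds for $W^c$.

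By Lemma \ref{lem:active}(4), the active domains of $\cH_1$ and $\cH_2$ belong to $\{W,W^c\}$. An active domain of $\cA_1$ is nested in one of these two halves which is active for $\cH_1$. By Lemma \ref{lem:clash}, that half is not active for $\cH_2$. Symmetrically, one of the two halves is active for $\cH_2$ and not for $\cH_1$. So at almost every $y$, the groupoid $\cH_1=\cG(G_U)$ has a unique active domain, which is a half. Call it $\theta_y(U)$. We have also shown that $\theta_y(U^c)=\theta_y(U)^c$.

\emph{Step 3: $\theta_y$ is an isomorphism.} There are countably many halves, so $\theta_y$ is defined for almost every $y$. It preserves nesting by Lemma \ref{lem:active}(3). Exchanging the two cocycles defines $\theta'_y$.

Suppose $\theta_y(U)=W$. By Step 1, $\theta'_y(W)\in\{U,U^c\}$. By Lemma \ref{lem:active}(2), $\cH_1$ has a periodic multicurve $\sigma$ whose complement consists of $W$ and pairs of pants. The group $G'_W$ has finite index in $\Stab\,\sigma$. Applying Lemma \ref{lem:basic}(1) twice, every element which is $\rho$-periodic for $\cG'(G'_W)$ is $\rho$-periodic for $\cG'(\Stab\,\sigma)$, and hence for $\cH_1$. So no curve lying in $U$ is $\rho$-periodic for $\cG'(G'_W)$. By Lemma \ref{lem:active}(2) this excludes $\theta'_y(W)=U^c$. Hence $\theta'_y\theta_y=\mathrm{id}$, and symmetrically $\theta_y\theta_y'=\mathrm{id}$.

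Finally, for $g\in G$ the bisection $\rho^{-1}(g)$ conjugates a restriction of $\cG(G_U)$ onto a restriction of $\cG(G_{gU})$. So $\rho'$ carries the active domain of the first to that of the second. This is the required equivariance.
\end{proof}

\section{Measure equivalence rigidity}\label{sec:ME}

Let $\Sigma$ be a coupling of $G$ and $G'$, and choose fundamental domains for the two actions whose intersection $Y$ has positive measure. The restriction $\cG$ of $(G\times G')\ltimes\Sigma$ to $Y$ carries the two coordinate cocycles $\rho,\rho'$. They are of orbit type, for the actions $G\curvearrowright\Sigma/G'$ and $G'\curvearrowright\Sigma/G$. By translating the fundamental domains, one finds countably many such sets $Y$ whose saturations cover $\Sigma$.

\begin{proof}[Proof of Theorem \ref{thm:class}]
Given a coupling, Theorem \ref{thm:extract} provides an isomorphism $\Half(S,K)\to\Half(S',K')$. Apply Lemma \ref{lem:tori} and Corollary \ref{cor:K}. The converse is clear.
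\end{proof}

From now on $S$ is admissible and $K$ is a large multiple.

\begin{lemma}\label{lem:ICC}
Every non-trivial element of $G^\pm$ has infinitely many $G$-conjugates.
\end{lemma}

\begin{proof}
Suppose $f$ centralises a finite index subgroup of $G$, and let $U$ be a half. Then $f$ centralises a finite index subgroup $H$ of $G_U$, so $H$ also has finite index in $G_{fU}$. Regard $H$ as a groupoid over a point. Its only active domain is both $U$ and $fU$. So $f$ fixes every half, and $f=1$ by Theorem \ref{thm:comb}.
\end{proof}

\begin{theorem}\label{thm:taut}
For every coupling $\Sigma$ of $G^\pm$ with itself there is a unique measurable map $\Phi\colon\Sigma\to G^\pm$ such that $\Phi((g_1,g_2)z)=g_2\Phi(z)g_1^{-1}$ for all $g_1,g_2\in G^\pm$ and almost every $z$.
\end{theorem}

\begin{proof}
View $\Sigma$ as a coupling of $G$ with itself, and take $Y,\cG,\rho,\rho'$ as above. By Theorems \ref{thm:extract} and \ref{thm:comb}, $\theta_y$ agrees on $\cT$ with a unique $\varphi(y)\in G^\pm$, and $\varphi$ is measurable. By uniqueness,
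\[\varphi(r(h))\rho(h)=\rho'(h)\varphi(s(h)).\]
So the formula $\Phi((g_1,g_2)y)=g_2\varphi(y)g_1^{-1}$ defines a $G\times G$-equivariant map on the saturation of $Y$. Patching countably many such maps defines $\Phi$ on $\Sigma$.

Let $\Phi'$ be another $G\times G$-equivariant map. Then $\Phi'\Phi^{-1}$ descends to the finite measure space $\Sigma/(G\times1)$. It pushes the measure forward to a finite measure on $G^\pm$ which is invariant under conjugation by $G$. By Lemma \ref{lem:ICC}, $\Phi'=\Phi$. Applying this to $\Phi'(z)=g_2^{-1}\Phi((g_1,g_2)z)g_1$, for $g_1,g_2\in G^\pm$, gives full equivariance.
\end{proof}

The passage from self-couplings to arbitrary couplings is a general principle due to Furman \cite{Fu1}. We use it in the following form, see \cite[Theorem 2.6]{BFS} and \cite[Section 6]{Kida}.

\begin{theorem}\label{thm:Furman}
Let $\Gamma$ be a countable group in which all non-trivial conjugacy classes are infinite. Suppose every coupling of $\Gamma$ with itself admits an equivariant measurable map to $\Gamma$, with the left-right action. Then for every coupling $\Sigma$ of $\Gamma$ with a countable group $\Lambda$ there are a homomorphism $\tau\colon\Lambda\to\Gamma$, with finite kernel and finite index image, and a measurable map $\Psi\colon\Sigma\to\Gamma$ with $\Psi((\gamma,\lambda)z)=\gamma\Psi(z)\tau(\lambda)^{-1}$.
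\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:ME}]
A group measure equivalent to $G$ is measure equivalent to $G^\pm$. By Lemma \ref{lem:ICC} and Theorem \ref{thm:taut}, Theorem \ref{thm:Furman} applies to $\Gamma=G^\pm$.
\end{proof}

\section{Orbit equivalence and algebraic rigidity}\label{sec:OE}

\begin{proof}[Proof of Theorem \ref{thm:OE}]
A stable orbit equivalence gives a coupling $\Sigma$ of $G^\pm$ and $\Lambda$ with $\Sigma/\Lambda\cong X$ and $\Sigma/G^\pm\cong Z$ \cite{Fu2}. Take $\tau$ and $\Psi$ from Theorem \ref{thm:Furman}. The set $\Sigma_0=\Psi^{-1}(1)$ is a fundamental domain for $G^\pm$, and it is invariant under the elements $(\tau(\lambda),\lambda)$. With this action of $\Lambda$ it is isomorphic to $Z$. Thus $\Sigma=G^\pm\times Z$, where $\Lambda$ acts by $\lambda(g,z)=(g\tau(\lambda)^{-1},\lambda z)$. The quotient $\Sigma/\Lambda$ is, by definition, the action induced from $\tau(\Lambda)\curvearrowright Z/\ker\tau$.
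\end{proof}

\begin{corollary}\label{cor:comm}
Every isomorphism $f\colon H\to H'$ between finite index subgroups of $G^\pm$ is the restriction of a unique inner automorphism.
\end{corollary}

\begin{proof}
The set of cosets of the graph of $f$ in $G^\pm\times G^\pm$, with counting measure, is a coupling. Let $g$ be the value of $\Phi$ at the trivial coset. Then $f(h)gh^{-1}=g$ for all $h\in H$. Uniqueness follows from Lemma \ref{lem:ICC}.
\end{proof}

\end{document}
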